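\documentclass[11pt]{article}
\usepackage[a4paper, total={5.9in, 9in}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\BM}{\mathbb{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dto}{\xrightarrow{\mathcal{D}}}

\title{Transferring limit theorems from independent data to time series via contiguity of the unordered sample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

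\begin{abstract}
We ask whether a limit theorem for independent observations can be carried over to a time series without examining the statistic again. For statistics that ignore the order of the data we give a positive answer. We prove that the unordered sample of a weakly dependent process and an i.i.d.\ sample with the same marginal distribution are mutually contiguous, and that their log-likelihood ratio is asymptotically an explicit degenerate $U$-statistic. Hence all rates of convergence in probability agree in the two models, and the limit law of any symmetric statistic is determined by its i.i.d.\ limit jointly with the empirical process. No smoothness, locality or moment condition is placed on the statistic. The result holds on Polish spaces and covers Gaussian ARMA processes as well as large classes of Markov and hidden Markov models. It requires a conditional density in $L^p$ for some $p>2$, and it is false for every $p<2$. Combined with self-normalization, it gives pivotal confidence intervals and tests of relevant hypotheses for estimators that need not be asymptotically linear. As an application we obtain the limit distribution of Chatterjee's rank correlation and of the Azadkia--Chatterjee coefficient for time series.
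\end{abstract}

\section{Introduction}

Most statistics are first understood for independent observations and are then applied to serially dependent data. Justifying the second step has produced a large literature. \citet{yoshihara} treats $U$-statistics; \citet{arconesyu} and \citet{dmr} consider empirical processes under entropy conditions; \citet{anevski} study order-restricted estimators; \citet{seootsu} develop cube root asymptotics; \citet{krebs} proves laws of large numbers for persistent Betti numbers. The self-normalization method of \citet{lobato} and \citet{shao}, which \citet{dkv} adapted to relevant hypotheses, avoids the estimation of long-run variances. It rests on a linear expansion of the estimator, and the remainder of that expansion has to be controlled under dependence for each new statistic. \citet{dettekroll} do this for the distance correlation. They use the Hoeffding decomposition and absolute regularity to show that the dependence acts only through a linear term, and they cancel the resulting unknown scale with a sequential process.

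Each of these proofs uses the structure of the statistic at hand. Where that structure is delicate, the theory has remained with independent data. An example is the rank correlation of \citet{chatterjee} and its multivariate version by \citet{azadkia}, whose limit distributions were found for i.i.d.\ samples by \citet{linhan} and \citet{gaohanli}. Results of a general kind are scarce. \citet{nobeldembo} show that uniform laws of large numbers extend to absolutely regular sequences. \citet{neumann} couples a dependent sample with an independent one so that their kernel density estimators are close, which makes the `whitening by windowing' effect of \citet{hart} precise for these estimators. The coupling of \citet{berbee} applies to all statistics, but it produces independent blocks, inside which the dependence remains. To our knowledge, it has been open whether there is a principle that converts i.i.d.\ limit distributions of general statistics into limit distributions for time series.

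In this paper we prove such a principle. All the statistics above are symmetric, so they see only the unordered sample. Let $L_n$ be the likelihood ratio of the unordered time series sample with respect to an i.i.d.\ sample from the same marginal distribution. We show that
\begin{equation}\label{eq:intro}
 \log L_n=\frac1{2n}\sum_{s\ne t}b(Z_s,Z_t)+\mathrm{const}+o_{\mathbb P}(1)
\end{equation}
for a square-integrable degenerate kernel $b$, which depends only on the bivariate distributions of the process. Thus the two models are contiguous once the order is forgotten, and Le Cam's third lemma transfers limit theorems from one to the other.

For a finite state space, \eqref{eq:intro} is a local limit theorem for occupation counts, which for Markov chains goes back to \citet{kolmogorov}. The difficulty in general spaces is that a statistic may depend on the sample at all scales, down to the gaps between neighbouring points. The closest results we know in this setting are those of \citet{hanniles} and \citet{lianghan}, who bound the $\chi^2$-divergence between a shuffled sample of \emph{independent} observations and an i.i.d.\ sample. A related Gaussian chaos limit for permanents appears in \citet{harchaoui}. A second moment bound cannot give \eqref{eq:intro}, because the limit of $L_n$ may have infinite variance (Remark \ref{rem:ar}).

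Our approach, like that of \citet{dettekroll}, uses the Hoeffding decomposition, but treats all bounded symmetric functions at once. We first show, by adapting an estimate of \citet{hanniles}, that a small fraction of the observations can be replaced by independent ones without visibly changing the law of the unordered sample. After averaging over the new observations, every bounded symmetric function has Hoeffding components of the same order as those of a smooth statistic. Absolute regularity then removes all components of order three and higher. Finally, the self-normalizer of \citet{dettekroll}, applied to block estimates, turns the resulting limit theorems into pivotal inference.

\section{Preliminaries}

\subsection{Symmetric statistics and the unordered sample}

Let $(Z_t)_{t\in\mathbb Z}$ be a strictly stationary process in a Polish space $\cZ$, with a marginal distribution $\pi$ that is not a point mass. Put $P_n=\pi^{\otimes n}$, and let $Q_n$ be the law of $(Z_1,\dots,Z_n)$ after an independent uniform permutation. A statistic is \emph{symmetric} if it is a measurable, permutation invariant function on $\cZ^n$. Its distribution under $Q_n$ is its distribution for the time series. The sequences $P_n$ and $Q_n$ are \emph{mutually contiguous} if $P_n(A_n)\to0$ is equivalent to $Q_n(A_n)\to0$ for all measurable sets $A_n$.

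Let $H$ be the Hilbert space of centred functions in $L^2(\pi)$. For $h\in H$ and a symmetric kernel $b\in H\otimes H$ we write
\[
 \G_n(h)=\frac1{\sqrt n}\sum_{t=1}^nh(Z_t),\qquad U_n(b)=\frac1n\sum_{1\le s\ne t\le n}b(Z_s,Z_t).
\]
We identify $b$ with its Hilbert--Schmidt operator $B$ on $H$. If $B$ has eigenvalues $b_i$, the Carleman determinant is $\det_2(\Id-B)=\prod_i(1-b_i)e^{b_i}$. It is continuous in the Hilbert--Schmidt norm \citep[Theorem 9.2]{simon}.

\subsection{The class of processes}

We allow for an unobserved process $(\Theta_t)$ in a Polish space, which may be constant. Let $\beta(k)$ denote the absolute regularity coefficients of $(Z_t,\Theta_t)$. That is, $\beta(k)$ is the total variation distance between the joint law of the variables with $t\le0$ and those with $t\ge k$ and the product of the two laws. For an integer $\ell\ge1$ put
\[
 R_t=\big((\Theta_{t+s})_{|s|<\ell},\,(Z_{t+s})_{0<|s|<\ell}\big).
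\]
We assume that $(\Theta_t)$ and $\ell$ can be chosen so that the following conditions hold.
\begin{itemize}
\item[(A1)] The process $(Z_t,\Theta_t)$ is strictly stationary, and $\beta(k)=O(k^{-r})$ for every $r$.
\item[(A2)] Given all $\Theta_t$ and all $Z_t$ with $t\neq0$, the variable $Z_0$ has a $\pi$-density $f(\cdot\mid R_0)$ that depends only on $R_0$. For some $p>2$ we have $\E\int f(z\mid R_0)^p\,\mathrm d\pi(z)<\infty$.
\item[(A3)] If $h\in H$ and $h(Z_0)$ is almost surely a function of $R_0$, then $h=0$.
\end{itemize}
Condition (A3) holds whenever $f>0$. The proofs use (A1) only for one sufficiently large $r$, depending on $p$. We give three families of examples.

\emph{Markov models.} Consider a Markov chain of finite order whose transition density, with respect to some probability measure, is bounded and bounded away from zero. It is uniformly ergodic, and $f$ is bounded and positive. This includes the autoregression $Z_t=m(Z_{t-1},\dots,Z_{t-k})+\varepsilon_t$ with bounded $m$ and Laplace, logistic or Student innovations.

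\emph{Hidden Markov models.} If the $Z_t$ are drawn independently given $(\Theta_t)$, from a law depending on $\Theta_t$, we take $\ell=1$. The assumptions hold if $(\Theta_t)$ is a finite irreducible aperiodic chain and the emission laws are equivalent, since then $0<f\le1/\min_u\mathbb P(\Theta_0=u)$.

\emph{Gaussian models.} A causal invertible Gaussian vector ARMA process with non-singular innovation covariance has a rational, positive definite spectral density. It can therefore be written as $\Theta_t+\varepsilon_t$, where $(\Theta_t)$ is another such process and $(\varepsilon_t)$ is independent non-singular Gaussian white noise. Then (A1) follows from \citet{mokkadem}. The density $f$ is positive and satisfies (A2) for $p<1+1/\rho$, where $\rho<1$ is the largest canonical correlation of $Z_0$ and $\Theta_0$. By Jensen's inequality the assumptions persist if $Z_t$ is replaced by a measurable function of $Z_t$.

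Let $g_k$ be the density of $(Z_0,Z_k)$ with respect to $\pi\otimes\pi$. We show in Lemma \ref{lem:operator} that $\sum_{k\ne0}(g_k-1)$ is the kernel of a Hilbert--Schmidt operator $A$ on $H$. The long-run covariance operator $\Gamma=\Id+A$ satisfies
\begin{equation}\label{eq:Gamma}
 \langle h,\Gamma h\rangle=\sum_{k\in\mathbb Z}\Cov\big(h(Z_0),h(Z_k)\big)\ge\mu_*\|h\|^2
\end{equation}
for some $\mu_*\in(0,1]$. Let $(e_i)$ be an orthonormal basis of $H$ with $\Gamma e_i=\mu_ie_i$, and let $b$ be the kernel of the Hilbert--Schmidt operator $B=\Id-\Gamma^{-1}$.

\section{Contiguity and pivotal inference for symmetric statistics}

Our main result identifies the likelihood ratio of the unordered sample. Below, $\omega_1,\omega_2,\dots$ are independent standard normal variables.

\begin{theorem}\label{thm:main}
Suppose that (A1)--(A3) hold. Then $Q_n$ has a density $L_n$ with respect to $P_n$, and under $P_n$
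\begin{equation}\label{eq:LR}
 L_n={\det}_2(\Id-B)^{1/2}\exp\big\{\tfrac12U_n(b)\big\}+o_{\mathbb P}(1)
 \dto\Lambda:=\prod_i\mu_i^{-1/2}\exp\big\{\tfrac12(1-\mu_i^{-1})\omega_i^2\big\}.
\end{equation}
We have $\Lambda>0$ almost surely and $\E\Lambda=1$. In particular, $P_n$ and $Q_n$ are mutually contiguous.
\end{theorem}

It follows that a symmetric statistic is $o_{\mathbb P}(a_n)$ or $\mathcal O_{\mathbb P}(a_n)$ for the time series if and only if it is so for independent data. Consistency, rates of convergence and stochastic expansions with symmetric remainders therefore need no new proof. The next result describes how limit distributions change.

\begin{theorem}\label{thm:transfer}
Suppose that (A1)--(A3) hold, and let $T_n$ be symmetric statistics with values in a Polish space. Assume that under $P_n$, for every $k$,
\begin{equation}\label{eq:joint}
 \big(T_n,\G_n(e_1),\dots,\G_n(e_k)\big)\dto(T,\omega_1,\dots,\omega_k).
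\end{equation}
Then, for the time series, the law of $T_n$ converges to $\E[\Lambda\mathbf 1\{T\in\cdot\,\}]$. This law is obtained by keeping the conditional distribution of $T$ given $(\omega_i)$ and changing the variance of each $\omega_i$ from $1$ to $\mu_i$.
\end{theorem}

Every tight sequence satisfies \eqref{eq:joint} along subsequences, so the theorem describes all possible limits. We call real symmetric statistics $T_n$ \emph{jointly normal with parameters} $(\sigma_0^2,\varphi)$, where $\varphi\in H$, if under $P_n$
\begin{equation}\label{eq:JN}
 T_n+\G_n(h)\dto\mathcal N\big(0,\sigma_0^2+2\langle\varphi,h\rangle+\|h\|^2\big)\qquad\text{for all }h\in H.
\end{equation}
This is a condition on independent data only. It implies $\sigma_0^2\ge\|\varphi\|^2$, with equality exactly when $T_n$ is asymptotically linear.

\begin{corollary}\label{cor:normal}
Suppose that (A1)--(A3) and \eqref{eq:JN} hold. Then, for the time series, $T_n\dto\mathcal N(0,\sigma^2)$, where
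\begin{equation}\label{eq:sigma}
 \sigma^2=\sigma_0^2+2\sum_{k\ge1}\Cov\big(\varphi(Z_0),\varphi(Z_k)\big)\ge\mu_*\sigma_0^2.
\end{equation}
\end{corollary}

We now remove the unknown $\sigma$. Let $\hat\theta_n$ be a symmetric estimator. Fix $K\ge2$, put $k=\lfloor n/K\rfloor$, and let $\hat\theta^{(i)}$ be the estimator computed from $Z_{(i-1)k+1},\dots,Z_{ik}$. For a probability measure $\gamma$ on $\{1/K,\dots,(K-1)/K\}$ define
\[
 \bar\theta_n(j/K)=\frac1j\sum_{i=1}^j\hat\theta^{(i)},\qquad
 V_n=\Big\{\int\lambda^4\big(\bar\theta_n(\lambda)-\bar\theta_n(1)\big)^2\,\mathrm d\gamma(\lambda)\Big\}^{1/2}.
\]
This is the normalizer of \citet{dettekroll}, with the sequential estimator built from a fixed number of blocks as in \citet{ibragimovmueller}.

\begin{theorem}\label{thm:pivot}
Suppose that (A1)--(A3) hold, and that $\sqrt n(\hat\theta_n-\theta_n)$ is jointly normal with $\sigma_0>0$ for some constants $\theta_n$. Then, for the time series,
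\[
 \frac{\bar\theta_n(1)-\theta_k}{V_n}\dto
 W:=\frac{\BM(1)}{\{\int\lambda^2(\BM(\lambda)-\lambda\BM(1))^2\,\mathrm d\gamma(\lambda)\}^{1/2}},
\]
where $\BM$ is a standard Brownian motion.
\end{theorem}

Let $w_{\alpha}$ be the $\alpha$-quantile of $W$. For $K=20$ and uniform $\gamma$ these quantiles are tabulated by \citet{dettekroll}. For the relevant hypotheses $H_0:\theta\le\Delta$ and $H_1:\theta>\Delta$ we obtain the following test.

\begin{proposition}\label{prop:test}
In the situation of Theorem \ref{thm:pivot}, let $\theta_n=\theta+o(n^{-1/2})$. Then the interval $\bar\theta_n(1)\pm w_{1-\alpha/2}V_n$ covers $\theta$ with probability tending to $1-\alpha$, and
\[
 \lim_{n\to\infty}\mathbb P\big(\bar\theta_n(1)>\Delta+w_{1-\alpha}V_n\big)=
 \begin{cases}0&\text{if }\theta<\Delta,\\ \alpha&\text{if }\theta=\Delta,\\ 1&\text{if }\theta>\Delta.\end{cases}
\]
\end{proposition}

\begin{remark}
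Theorem \ref{thm:transfer} is not confined to normal limits. Suppose that under $P_n$ the difference $T_n-\G_n(\varphi)$ converges to some $T'$ and is asymptotically independent of the empirical process. Then the limit for the time series is the sum of $T'$ and an independent $\mathcal N(0,\langle\varphi,\Gamma\varphi\rangle)$ variable. By the convolution theorem \citep[Section 3.3]{bkrw}, this applies to every regular estimator of a pathwise differentiable parameter in the nonparametric model. For $\varphi=0$ the limit does not change at all, which is a general form of whitening by windowing.
\end{remark}

\begin{remark}\label{rem:ar}
For a standardized Gaussian AR(1) process with coefficient $\rho$, the $e_i$ are the normalized Hermite polynomials, and Mehler's formula gives
\[
 \mu_i=\frac{1+\rho^i}{1-\rho^i},\qquad b(x,y)=\sum_{i\ge1}\frac{2\rho^i}{1+\rho^i}\,e_i(x)e_i(y).
\]
Contiguity holds for all $|\rho|<1$. On the other hand, $\E\Lambda^2=\infty$ as soon as $\mu_1\ge2$, that is, for $\rho\ge1/3$. By Fatou's lemma the $\chi^2$-divergence of $Q_n$ from $P_n$ then tends to infinity.
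\end{remark}

\section{Behaviour Outside the Assumptions}

Fast mixing alone does not imply contiguity. The exponent in (A2) cannot be lowered below $2$, and (A3) cannot be omitted.

\begin{proposition}\label{prop:sharp}
In each of the following cases there is a process for which the total variation distance between $P_n$ and $Q_n$ tends to $1$.
\begin{itemize}
\item[(a)] Conditions (A1) and (A3) hold, and (A2) holds with every $p\in[1,2)$.
\item[(b)] Conditions (A1) and (A2) hold, and $f$ is bounded.
\end{itemize}
\end{proposition}

The threshold $2$ has a simple reason. The limits of the empirical process in the two models are Gaussian with covariances $\Id$ and $\Gamma$, and such laws can be equivalent only if $\Gamma-\Id$ has a square-integrable kernel. We do not settle the case $p=2$.

\section{Chatterjee's Correlation for Time Series}\label{sec:xi}

Let $Z_t=(X_t,Y_t)\in\mathbb R^d\times\mathbb R$. Assume that $X_0$ has a Lebesgue density and that $Y_0$ has a continuous distribution function $F_Y$. Let $r_i$ be the rank of $Y_i$. The coefficients of \citet{azadkia} and, for $d=1$, of \citet{chatterjee} are
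\[
 \xi_n=\frac6{n^2-1}\sum_{i=1}^nr_i\wedge r_{\nu(i)}-\frac{2n+1}{n-1}
 \qquad\text{and}\qquad
 \xi_n=1-\frac3{n^2-1}\sum_{i=1}^n|r_i-r_{\nu(i)}|.
\]
In the first case $X_{\nu(i)}$ is the nearest neighbour of $X_i$. In the second it is the right neighbour, with $\nu(i)=i$ for the largest observation. Both statistics estimate the dependence measure $\xi$ of \citet{dss}, and they are not asymptotically linear in general.

Let $\theta_n$ be the expectation of $\xi_n$ under $P_n$, and let $\sigma_0^2$ be the limit of $n\Var(\xi_n)$ under $P_n$. Put $\bar F_x(v)=\mathbb P(F_Y(Y_0)\ge v\mid X_0=x)$ and $h_0(x,y)=\E\bar F_{X_0}(F_Y(y))^2$. Let $\varphi\in H$ be the centred version of the function
\begin{equation}\label{eq:phi}
 (x,y)\mapsto6\Big\{2\int_0^{F_Y(y)}\bar F_x(v)\,\mathrm dv-\int_0^1\bar F_x(v)^2\,\mathrm dv+h_0(x,y)\Big\}.
\end{equation}

\begin{corollary}\label{cor:xi}
Suppose that (A1)--(A3) hold and that $Y_0$ is not almost surely a function of $X_0$. Then, for both coefficients, $\sqrt n(\xi_n-\theta_n)\dto\mathcal N(0,\sigma^2)$, where $\sigma^2>0$ is given by \eqref{eq:sigma} and \eqref{eq:phi}. Moreover, Theorem \ref{thm:pivot} applies.
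\end{corollary}

If $X_0$ and $Y_0$ are independent, then $\bar F_x(v)=1-v$ and $\varphi=0$. Chatterjee's limit $\sqrt n\xi_n\dto\mathcal N(0,2/5)$ therefore remains valid under serial dependence, and his test needs no correction.

For Proposition \ref{prop:test} we need $\theta_n=\xi+o(n^{-1/2})$, which again concerns independent data only. By \citet[Proposition 1.1]{linhan} it holds if $d=1$, $X_0$ has exponential tails, and $\mathbb P(Y_0\ge y\mid X_0=x)$ is Lipschitz in $x$, uniformly in $y$, with a constant of polynomial growth. In this case we obtain pivotal confidence intervals for $\xi$ and a pivotal test of $\xi\le\Delta$.

\section{Conclusions}

For the processes considered here, the unordered sample retains asymptotically only one trace of the serial dependence, namely the long-run covariance of the empirical process. The limit theory of symmetric statistics thus reduces to the independent case, and self-normalization removes the one unknown scale that remains in a normal limit.

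The results concern a fixed process and convergence in probability or in distribution. They give no rates for the distributional approximation and no convergence of moments. They do not cover overlapping delay vectors, or processes with clusters of extremes such as GARCH models. It would be interesting to replace the finite range in (A2) by a decay condition.

\section{Proofs}

\subsection{Preliminaries and Proof of Theorem \ref{thm:main}}

The letter $c$ denotes constants that depend only on the process. For a bounded measurable function $\Psi$ of variables $z_t$, we write $\E\Psi$ for its expectation at $z_t=Z_t$. The operator $E_t$ integrates the argument $z_t$ with respect to $\pi$, and $D_t=\Id-E_t$. For a finite partition of $\cZ$ into cells of positive $\pi$-measure, $\Pi$ replaces a function by its $\pi$-averages over the cells, and $\Pi_t$ does so in the argument $z_t$. All these operators commute, and $E_t\Pi_t=E_t$. A set as a subscript denotes a product, as in $E_S=\prod_{t\in S}E_t$. We write $[n]=\{1,\dots,n\}$ and $q=p/(p-1)<2$.

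We use two inequalities repeatedly. By (A2) and H\"older's inequality with respect to $\mathbb P\otimes\pi$,
\begin{equation}\label{eq:holder}
 \E|\Psi|\le c\,\big(\E E_t|\Psi|^a\big)^{1/a}\qquad\text{for }a\in\{q,2\}\text{ and every }t.
\end{equation}
Next, suppose that each argument of $\Psi$ lies either in an interval $S$ or at distance more than $m$ from $S$. Let $\E'$ denote the expectation when $(Z_t)_{t\in S}$ is replaced by an independent copy. Three applications of the definition of $\beta$ give
\begin{equation}\label{eq:decouple}
 |\E\Psi-\E'\Psi|\le6\beta(m)\sup|\Psi|.
\end{equation}

\begin{lemma}\label{lem:operator}
We have $Q_n\ll P_n$ and $\sum_{k\neq0}k^2\|g_k-1\|_2<\infty$. Moreover, \eqref{eq:Gamma} holds for some $\mu_*\in(0,1]$.
\end{lemma}

\begin{proof}
For $0\le\Psi\le1$, \eqref{eq:holder} gives $\E\Psi\le c(\E E_t\Psi)^{1/2}$. Applying this for $t=1,\dots,n$ shows that $E_{[n]}\Psi=0$ implies $\E\Psi=0$. This proves absolute continuity. By \eqref{eq:holder} and duality, $\|g_k\|_p\le c$. Since $\|g_k-1\|_1\le2\beta(|k|)$, interpolation yields $\|g_k-1\|_2\le c\beta(|k|)^{(p-2)/(2p-2)}$, and the series converges.

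The operator $\Gamma$ is non-negative and is a compact perturbation of the identity, so it remains to show that it is injective. Let $\Gamma h=0$ and $c_k=\Cov(h(Z_0),h(Z_k))$, so that $\sum_kc_k=0$. With $w_t=(1-|t|/m)_+$ we get
\[
 \E\Big(\sum_tw_th(Z_t)\Big)^2=-\frac12\sum_kc_k\sum_t(w_{t+k}-w_t)^2\le\frac1m\sum_kk^2|c_k|\xrightarrow[m\to\infty]{}0.
\]
As $w_0=1$, the variable $h(Z_0)$ is almost surely a function of $(Z_t)_{t\ne0}$. By (A2) it then equals $\int h(z)f(z\mid R_0)\,\mathrm d\pi(z)$, and (A3) gives $h=0$.
\end{proof}

The next lemma adapts the method of \citet{hanniles}, which combines the complex Wick formula with a bound for elementary symmetric polynomials. We need a version in which the functions do not sum to zero.

\begin{lemma}\label{lem:permanent}
Let $u_1,\dots,u_N\in H$, $v=N^{-1/2}\sum_ju_j$ and $C_N=N^{-1}\sum_ju_j\otimes u_j$. Suppose that
\begin{equation}\label{eq:good}
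 \|C_N\|_{\mathrm{op}}\le\rho<1,\qquad\tr C_N\le L,\qquad\|v\|^2\le L.
\end{equation}
Let $\Phi$ be the average of $\prod_j(1+u_j(z_j))$ over all permutations of $z_1,\dots,z_N$, and let $\Phi_d$ be its Hoeffding component of order $d$ in $L^2(\pi^{\otimes N})$. Then $\sum_dd^2\|\Phi_d\|_2^2\le c_{\rho,L}^2$ for a constant that depends only on $\rho$ and $L$.
\end{lemma}

\begin{proof}
Let $\phi_d$ be the symmetrization of $\sum_{j_1<\dots<j_d}u_{j_1}\otimes\dots\otimes u_{j_d}$. Expanding the product gives $\Phi_d=\binom Nd^{-1}\sum_{|S|=d}\phi_d(z_S)$, and the summands are orthogonal. Let $\zeta$ be an isonormal complex Gaussian process on $H$, and let $s_d$ be the $d$-th elementary symmetric polynomial in $\zeta(u_1),\dots,\zeta(u_N)$. By Wick's formula, both $\E|s_d|^2$ and $d!\|\phi_d\|_2^2$ equal the sum of all $d\times d$ subpermanents of the matrix $(\langle u_i,u_j\rangle)$. Hence
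\begin{equation}\label{eq:wick}
 \|\Phi_d\|_2^2=\frac{\E|s_d|^2}{d!\binom Nd}.
\end{equation}

Put $a=2L/(1-\rho)$ and $y=N^{-1}\sum_j|\zeta(u_j)|^2+|\zeta(v)|^2/a$. For $w\in\mathbb C$ we have $2|w||\zeta(v)|/\sqrt N\le a/N+|w|^2|\zeta(v)|^2/a$. The inequality of arithmetic and geometric means therefore gives
\[
 \prod_{j=1}^N|1+w\zeta(u_j)|^2\le(1+a/N+|w|^2y)^N\le e^a(1+|w|^2y)^N.
\]
By Cauchy's coefficient estimate, for $1\le d\le N$,
\[
 |s_d|^2\le e^a\inf_{r>0}\frac{(1+r^2y)^N}{r^{2d}}=\frac{e^ay^dN^N}{d^d(N-d)^{N-d}}\le e^{a+1}\sqrt d\binom Ndy^d.
\]
The last step uses that $k!\,e^k/k^k$ is increasing in $k$ and that $d!\le e\sqrt d\,(d/e)^d$.

The operator $\tilde C=C_N+v\otimes v/a$ has norm at most $(1+\rho)/2$ and trace at most $L+1$. The variable $y$ is a sum of independent standard exponential variables weighted by the eigenvalues of $\tilde C$. For $\vartheta=4/(3+\rho)>1$ it follows that $\E e^{\vartheta y}=\det(\Id-\vartheta\tilde C)^{-1}$ is bounded in terms of $\rho$ and $L$. Now \eqref{eq:wick} gives
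\[
 \|\Phi_d\|_2^2\le e^{a+1}\sqrt d\;\E y^d/d!\le e^{a+1}\sqrt d\;\vartheta^{-d}\,\E e^{\vartheta y},
\]
and the claim follows by summation.
\end{proof}

For $\delta\in(0,1)$ put $N=\lfloor n/\ell\rfloor$ and $M=\lfloor\delta N\rfloor$. We call the times $\ell,2\ell,\dots,N\ell$ \emph{marked}. Let $J$ be a uniformly chosen set of $M$ marked times, independent of the process, and let $I=[n]\setminus J$. Applying $E_J$ amounts to replacing the observations in $J$ by independent ones. Define
\[
 \varrho_n(\delta)=\sup_{F,\Psi}\big|\E\big[(F-E_JF)\Psi\big]\big|,
\]
where $F$ is a symmetric function of $z_1,\dots,z_n$, $\Psi$ is a function of $(z_t)_{t>n}$, and both are bounded by $1$.

\begin{lemma}\label{lem:resample}
It holds that $\lim_{\delta\downarrow0}\limsup_{n\to\infty}\varrho_n(\delta)=0$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be generated by all $\Theta_t$ and all unmarked $Z_t$, $t\in\mathbb Z$. Then $\Psi$ and $R_\ell,\dots,R_{N\ell}$ are $\mathcal G$-measurable. By (A2), given $\mathcal G$, each marked observation is independent of the collection of all the others. So the marked observations are conditionally independent, with densities $1+u_j:=f(\cdot\mid R_{j\ell})$.

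Given $\mathcal G$, regard $F$ as a symmetric function of the marked arguments. Let $\bar E$ be the average of $E_J$ over $J$. This operator is self-adjoint on $L^2(\pi^{\otimes N})$ and preserves symmetry. It multiplies Hoeffding components of order $d$ by the probability that $J$ avoids $d$ given times, which lies in $[1-d\delta,1]$. On the event \eqref{eq:good}, Lemma \ref{lem:permanent} therefore gives
\[
 \big|\E[F-E_JF\mid\mathcal G]\big|=\Big|\int(F-\bar EF)\,\Phi\,\mathrm d\pi^{\otimes N}\Big|\le\|\Phi-\bar E\Phi\|_2\le\delta c_{\rho,L}.
\]

It remains to bound the probability that \eqref{eq:good} fails. The sequence $(u_j)$ is stationary and ergodic in $H$, with $\E u_1=0$ and $\E\|u_1\|^p<\infty$. The operator $C=\E[u_1\otimes u_1]$ has finite trace. By (A3),
\[
 \langle h,Ch\rangle=\E\big(\E[h(Z_0)\mid R_0]\big)^2<\|h\|^2\qquad\text{for }h\ne0.
\]
Since $C$ is compact, $\|C\|_{\mathrm{op}}<1$. Fix $\rho\in(\|C\|_{\mathrm{op}},1)$. By the ergodic theorem, $C_N\to C$ in Hilbert--Schmidt norm and $\tr C_N\to\tr C$ almost surely. The covariance inequality of \citet[Lemma 1]{yoshihara} gives $|\E\langle u_1,u_{1+k}\rangle|\le c\beta(k-2)^{1-2/p}$ for $k\ge3$, so that $\E\|v\|^2\le c$. For $L>\tr C$ we conclude from Markov's inequality that
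\[
 \limsup_{n\to\infty}\varrho_n(\delta)\le\delta c_{\rho,L}+c/L.
\]
Let $\delta\downarrow0$ and then $L\to\infty$.
\end{proof}

For fixed $I$, let $\cS_M$ be the class of measurable functions $G$ on $\cZ^I$ such that
\begin{equation}\label{eq:smooth}
 \sup E_S(D_SG)^2\le|S|!\,M^{-|S|}\qquad\text{for all }S\subseteq I.
\end{equation}
The supremum is over the remaining arguments. For $S=\emptyset$ the condition reads $|G|\le1$.

\begin{lemma}\label{lem:smooth}
If $F$ is symmetric and $|F|\le1$, then $E_JF\in\cS_M$. The class $\cS_M$ is preserved by the operators $E_t$, $\Pi_t$, $D_t/2$ and $(\Id-\Pi_t)/2$.
\end{lemma}

\begin{proof}
Let $|S|=j$ and fix the arguments outside $S\cup J$. Then $F$ is a symmetric function of $M+j$ variables. Its Hoeffding decomposition has $\binom{M+j}j\ge M^j/j!$ orthogonal terms of order $j$. They have equal norms, and one of them is $D_SE_JF$. Their squared norms sum to at most $1$, which proves \eqref{eq:smooth}. The claim for $E_t$ and $\Pi_t$ follows from Jensen's inequality. The other two follow because $\cS_M$ is convex and $\cS_M=-\cS_M$.
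\end{proof}

The following lemma is the counterpart of the remainder estimate for $V$-statistics in \citet{dettekroll}. Put
\[
 \epsilon(\Pi)=\sum_{k\ne0}\big\|\big((\Id-\Pi)\otimes\Id\big)(g_k-1)\big\|_2.
\]

\begin{lemma}\label{lem:replace}
Fix $\delta$ and $\Pi$. As $n\to\infty$, uniformly in $I$ and $G\in\cS_M$,
\[
 |\E G-\E\Pi_IG|\le c\,\epsilon(\Pi)/\delta+o(1).
\]
\end{lemma}

\begin{proof}
Since $\sum_{j\ge1}q^{-j}=p-1>1$ and $2/q>1$, there are an integer $\kappa\ge2$ and $\eta>0$ with
\begin{equation}\label{eq:eta}
 1+2\eta=\min\big\{2/q,\ q^{-1}+\dots+q^{-\kappa}\big\}.
\end{equation}
Put $m=\lfloor n^{\eta/(2\kappa)}\rfloor$. By (A1), $nm\beta(m)\to0$. We have $G-\Pi_IG=\sum_{t\in I}G_t$ with
\[
 G_t=(\Id-\Pi_t)\,\Pi_{\{s\in I:\,s<t\}}G,
\]
and $G_t=D_tG_t$. Fix $t$ and let $O=\{s\in I:0<|s-t|\le2m\}$. We call the arguments at distance more than $2m$ from $t$ \emph{remote}. Expand $\prod_{s\in O}(E_s+D_s)$, and group the terms with at least $\kappa$ factors $D_s$ according to the first $\kappa$ of them. This gives the truncated Hoeffding decomposition
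\begin{equation}\label{eq:hoeffding}
 G_t=\sum_{S\subseteq O,\ |S|<\kappa}D_SE_{O\setminus S}G_t
 +\sum_{S\subseteq O,\ |S|=\kappa}D_SE_{\{s\in O\setminus S:\,s<\max S\}}G_t.
\end{equation}
Let $\phi$ be the term belonging to $S$. By Lemma \ref{lem:smooth}, $2^{-\kappa-1}\phi\in\cS_M$. Moreover, $\phi=D_s\phi$ for all $s\in S\cup\{t\}$. We distinguish three cases.

\emph{Case 1: $S=\emptyset$, or $S=\{s\}$ with $|s-t|>m$.} Apart from $z_t$, the function $\phi$ has no argument within distance $m$ of $t$. Since $E_t\phi=0$, \eqref{eq:decouple} gives $|\E\phi|\le c\beta(m)$.

\emph{Case 2: $S=\{s\}$ with $|s-t|\le m$.} Here $\phi$ depends only on $z_t$, $z_s$ and the remote arguments. By \eqref{eq:decouple} we may treat $(Z_t,Z_s)$ as independent of the remote variables, at a cost of $c\beta(m)$. For fixed remote arguments, $\phi$ has norm at most $c/M$ in $L^2(\pi\otimes\pi)$ by \eqref{eq:smooth}. It has integral zero and satisfies $\phi=(\Id-\Pi_t)\phi$. The Cauchy--Schwarz inequality yields
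\[
 |\E\phi|\le\frac cM\big\|\big((\Id-\Pi)\otimes\Id\big)(g_{s-t}-1)\big\|_2+c\beta(m).
\]

\emph{Case 3: $|S|\ge2$.} Enumerate $S\cup\{t\}$ as $t_1,\dots,t_k$ with $t_k=t$, so that $k\ge3$. Put
\[
 \psi_j=M^jE_{t_1}\cdots E_{t_j}\phi^2,\qquad y_j=\E\psi_j.
\]
Then $0\le\psi_j\le c$ by \eqref{eq:smooth}, and $E_{t_{j+1}}\psi_j=\psi_{j+1}/M$. Apply \eqref{eq:holder} to $\phi$ with $a=2$, and to $\psi_j$ with $a=q$. Since $\psi_j^q\le c\psi_j$, we obtain
\begin{equation}\label{eq:recursion}
 \E|\phi|\le c\,(y_1/M)^{1/2},\qquad y_j\le c\,(y_{j+1}/M)^{1/q}\quad(1\le j<k).
\end{equation}
If $|S|=\kappa$, then $k=\kappa+1$. Starting from $y_k\le c$, we get $y_1\le cM^{-(q^{-1}+\dots+q^{-\kappa})}$. If $|S|<\kappa$, then $\psi_{k-1}$ depends only on $z_t$ and the remote arguments. So \eqref{eq:decouple} gives $y_{k-1}\le y_k/M+c\beta(m)\le c/M$. By \eqref{eq:recursion}, $y_{j+1}\le c/M$ implies $y_j\le cM^{-2/q}\le c/M$. Since $k\ge3$, it follows that $y_1\le cM^{-2/q}$. In both situations \eqref{eq:eta} and \eqref{eq:recursion} give $\E|\phi|\le cM^{-1-\eta}$.

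There are at most $4m+1$ terms in Cases 1 and 2, and at most $cm^\kappa\le cn^{\eta/2}$ terms in \eqref{eq:hoeffding}. Summing over $S$ and $t$, we find
\[
 |\E G-\E\Pi_IG|\le c\,\frac nM\,\epsilon(\Pi)+c\,nm\beta(m)+c\,n^{1+\eta/2}M^{-1-\eta}.
\]
The claim follows because $M/n\to\delta/\ell$.
\end{proof}

Put $\Gamma_\Pi=\Id+\Pi A\Pi$, which satisfies $\Gamma_\Pi\ge\mu_*\Id$. Let $b_\Pi$ be the kernel of $B_\Pi=\Id-\Gamma_\Pi^{-1}$. The next proof uses the known principle that a central limit theorem and an independent smooth component together imply a local limit theorem; see \citet{mcdonald} and \citet{rollinross}.

\begin{lemma}\label{lem:local}
For every fixed partition with at least two cells we have, under $P_n$,
\[
 \Pi_{[n]}L_n={\det}_2(\Id-B_\Pi)^{1/2}\exp\big\{\tfrac12U_n(b_\Pi)\big\}+o_{\mathbb P}(1).
\]
\end{lemma}

\begin{proof}
Suppose that there are $k+1$ cells. Take the vector of centred counts in the first $k$ cells, add an independent uniform variable on $[0,1)^k$, and divide by $\sqrt n$. Call the result $\Upsilon_n$, and let $\mathsf p_n$ and $\mathsf q_n$ be its Lebesgue densities under $P_n$ and $Q_n$. Since $L_n$ is symmetric, $\Pi_{[n]}L_n$ is the likelihood ratio of the counts. It therefore equals $\mathsf q_n(\Upsilon_n)/\mathsf p_n(\Upsilon_n)$.

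By the multinomial local limit theorem and Scheff\'e's lemma, $\mathsf p_n$ converges in $L^1$ to a normal density $\mathsf p$. By the central limit theorem for bounded mixing sequences \citep{ibragimov}, $\mathsf q_n$ converges weakly to a normal law. This law has a density $\mathsf q$ by \eqref{eq:Gamma}. We claim that $\mathsf q_n\to\mathsf q$ in $L^1$.

Let $\tilde{\mathsf q}_n$ be the density of $\Upsilon_n$ after the observations in $J$ have been replaced by independent ones. Then $\|\mathsf q_n-\tilde{\mathsf q}_n\|_1\le\varrho_n(\delta)$. The new observations contribute an independent multinomial vector with $M$ trials. Hence $\tilde{\mathsf q}_n$ is the convolution of a probability measure with a density that converges in $L^1$ to a normal density $\mathsf p^\delta$. Let $\chi_\tau$ be a continuous probability density supported in the ball of radius $\tau$. Then
\[
 \limsup_{n\to\infty}\|\mathsf q_n-\mathsf q_n*\chi_\tau\|_1\le2\limsup_{n\to\infty}\varrho_n(\delta)+\|\mathsf p^\delta-\mathsf p^\delta*\chi_\tau\|_1.
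\]
By weak convergence, $\mathsf q_n*\chi_\tau\to\mathsf q*\chi_\tau$ pointwise, and so in $L^1$. Letting $\tau\downarrow0$ and then $\delta\downarrow0$ proves the claim, by Lemma \ref{lem:resample}.

Under $P_n$, the variables $(|\mathsf q_n-\mathsf q|/\mathsf p_n)(\Upsilon_n)$ and $(|\mathsf p_n-\mathsf p|/\mathsf p_n)(\Upsilon_n)$ thus tend to zero in mean. Since $\Upsilon_n$ is tight, $\Pi_{[n]}L_n=(\mathsf q/\mathsf p)(\Upsilon_n)+o_{\mathbb P}(1)$. In an orthonormal basis of $\Pi H$, the two normal laws have covariances $\Id$ and $\Gamma_\Pi$. By continuity the uniform variable can be dropped, and we get
\[
 \Pi_{[n]}L_n=\det(\Id-B_\Pi)^{1/2}\exp\Big\{\frac1{2n}\sum_{s,t=1}^nb_\Pi(Z_s,Z_t)\Big\}+o_{\mathbb P}(1).
\]
Finally, $n^{-1}\sum_tb_\Pi(Z_t,Z_t)\to\tr B_\Pi$ by the law of large numbers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F$ be symmetric with $|F|\le1$. Then $\Pi_{[n]}F$ has the same properties, and $E_J\Pi_{[n]}F=\Pi_IE_JF$. We apply the definition of $\varrho_n(\delta)$ to both functions, and Lemmas \ref{lem:smooth} and \ref{lem:replace} conditionally on $J$. Since $\Pi_{[n]}$ is self-adjoint and $L_n-\Pi_{[n]}L_n$ is symmetric, this gives
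\begin{equation}\label{eq:sufficient}
 \|L_n-\Pi_{[n]}L_n\|_{L^1(P_n)}=\sup_F|\E F-\E\Pi_{[n]}F|\le2\varrho_n(\delta)+c\,\epsilon(\Pi)/\delta+o(1).
\end{equation}

The Borel $\sigma$-algebra of $\cZ$ is countably generated, so there is a sequence of partitions along which $\Pi\to\Id$ strongly on $L^2(\pi)$. Along this sequence $\epsilon(\Pi)\to0$, by Lemma \ref{lem:operator} and dominated convergence. As $\delta$ is arbitrary, \eqref{eq:sufficient} and Lemma \ref{lem:resample} yield
\[
 \lim_{\Pi}\limsup_{n\to\infty}\|L_n-\Pi_{[n]}L_n\|_{L^1(P_n)}=0.
\]
Moreover, $B_\Pi-B=\Gamma^{-1}(\Pi A\Pi-A)\Gamma_\Pi^{-1}\to0$ in Hilbert--Schmidt norm. Hence the Carleman determinants converge. Under $P_n$ the second moment of $U_n(b)-U_n(b_\Pi)$ is at most $2\|b-b_\Pi\|_2^2$ for all $n$, and that of $U_n(b)$ is at most $2\|b\|_2^2$. Together with Lemma \ref{lem:local}, this proves the expansion in \eqref{eq:LR}.

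Under $P_n$ we have $U_n(e_i\otimes e_i)=\G_n(e_i)^2-1+o_{\mathbb P}(1)$. Truncating the series $b=\sum_i(1-\mu_i^{-1})e_i\otimes e_i$ and using the same second moment bound, we obtain
\begin{equation}\label{eq:chaos}
 U_n(b)\dto\sum_i(1-\mu_i^{-1})(\omega_i^2-1).
\end{equation}
This gives $L_n\dto\Lambda$. Since $\mu_i\ge\mu_*$ and $\sum_i(\mu_i-1)^2<\infty$, Kakutani's theorem shows that $\bigotimes_i\mathcal N(0,\mu_i)$ is equivalent to $\bigotimes_i\mathcal N(0,1)$, with density $\Lambda$. Thus $\Lambda>0$ and $\E\Lambda=1$. Mutual contiguity follows from Le Cam's first lemma.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:transfer} and Corollary \ref{cor:normal}}

By \eqref{eq:joint}, the truncation that led to \eqref{eq:chaos} gives $(T_n,L_n)\dto(T,\Lambda)$ under $P_n$. The $L_n$ are uniformly integrable, because they are non-negative and have the same mean as their limit. For bounded continuous $\psi$ it follows that
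\[
 \int\psi(T_n)\,\mathrm dQ_n=\int\psi(T_n)L_n\,\mathrm dP_n\to\E[\psi(T)\Lambda].
\]
The density $\Lambda$ is a function of $(\omega_i)$, so it leaves the conditional law of $T$ unchanged. This proves Theorem \ref{thm:transfer}.

Under \eqref{eq:JN}, the Cram\'er--Wold device gives \eqref{eq:joint} with $T=T'+\sum_i\langle\varphi,e_i\rangle\omega_i$, where $T'\sim\mathcal N(0,\sigma_0^2-\|\varphi\|^2)$ is independent of $(\omega_i)$. The limit for the time series is therefore centred normal with variance $\sigma_0^2-\|\varphi\|^2+\langle\varphi,\Gamma\varphi\rangle$. Corollary \ref{cor:normal} now follows from \eqref{eq:Gamma}. \qed

\subsection{Proofs of Theorem \ref{thm:pivot} and Proposition \ref{prop:test}}

We first show that, for $F$ and $\Psi$ as in the definition of $\varrho_n(\delta)$,
\begin{equation}\label{eq:blocks}
 \sup_{F,\Psi}|\E[F\Psi]-\E F\,\E\Psi|\xrightarrow[n\to\infty]{}0.
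\end{equation}
Replacing $F$ by $G=E_JF$ changes the difference by at most $2\varrho_n(\delta)$. Condition on $J$, and put $m=\lfloor n^{1/4}\rfloor$ and $G'=E_{I\cap(n-m,n]}G$. Then $G-G'$ is a sum of at most $m$ terms $D_tG''$ with $G''\in\cS_M$. By \eqref{eq:holder} and \eqref{eq:smooth}, $\E|G-G'|\le cmM^{-1/2}\to0$. The covariance of $G'$ and $\Psi$ is at most $2\beta(m)$ in absolute value. Letting $n\to\infty$ and then $\delta\downarrow0$ proves \eqref{eq:blocks}.

Let $T^{(i)}=\sqrt k(\hat\theta^{(i)}-\theta_k)$. By Corollary \ref{cor:normal} and stationarity, each $T^{(i)}$ converges to $\mathcal N(0,\sigma^2)$, and $\sigma>0$. Apply \eqref{eq:blocks} with block length $k$ to the real and imaginary parts of characteristic functions, one block at a time. This shows that $T^{(1)},\dots,T^{(K)}$ are asymptotically independent. Therefore
\[
 \big(\sqrt n\,\lambda(\bar\theta_n(\lambda)-\theta_k)\big)_{\lambda=1/K,\dots,1}\dto\big(\sigma\BM(\lambda)\big)_{\lambda=1/K,\dots,1}.
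\]
The denominator of $W$ is positive almost surely, so Theorem \ref{thm:pivot} follows from the continuous mapping theorem.

For Proposition \ref{prop:test}, note that $\sqrt nV_n$ has a positive limit in distribution. Hence $\theta_k$ may be replaced by $\theta$ in Theorem \ref{thm:pivot}, and $(\theta-\Delta)/V_n$ tends to $+\infty$ or $-\infty$ in probability when $\theta>\Delta$ or $\theta<\Delta$. Both claims follow, since $W$ has a continuous symmetric distribution. \qed

\subsection{Proof of Proposition \ref{prop:sharp}}

(a) Let $\pi(i)=2^{-i}$ for $i\ge1$. Consider the Markov chain that stays where it is with probability $1/2$ and otherwise draws a new state from $\pi$. Take $\ell=2$ and $\Theta_t$ constant. Then $\beta(k)\le2^{-k}$ and $0<f(i\mid R_0)\le1/\pi(i)$. For $1\le p<2$,
\[
 \E\int f(z\mid R_0)^p\,\mathrm d\pi(z)=\E f(Z_0\mid R_0)^{p-1}\le\sum_i\pi(i)^{2-p}<\infty.
\]
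Here $\Cov(h(Z_0),h(Z_k))=2^{-|k|}\|h\|^2$, so the long-run covariance operator is $3\,\Id$. For bounded orthonormal $h_1,\dots,h_k\in H$, the statistic $k^{-1}\sum_i\G_n(h_i)^2$ converges to $\chi_k^2/k$ under $P_n$ and to $3\chi_k^2/k$ under $Q_n$. Consider the event that it exceeds $2$, and let $k\to\infty$.

(b) Let $(\Theta_t)$ be i.i.d.\ uniform on $\{0,1\}$, let $Z_t=\Theta_t-\Theta_{t-1}$, and take $\ell=2$. Then $f\le4$. The event $|\sum_{t\le n}Z_t|\le1$ has $Q_n$-probability $1$, and its $P_n$-probability tends to $0$. \qed

\subsection{Proof of Corollary \ref{cor:xi}}

It suffices to verify \eqref{eq:JN} for $T_n=\sqrt n(\xi_n-\theta_n)$, so all observations in this proof are i.i.d. Put $\tilde Y_i=F_Y(Y_i)$ and, for bounded $h$,
\[
 S_n(h)=\sum_{i=1}^n\big\{\tilde Y_i\wedge\tilde Y_{\nu(i)}+h(Z_i)\big\}.
\]
We use two results of \citet[Proposition 1.2 and Theorem 1.3]{linhan}. The limit $\sigma_0^2$ exists and is positive, and $T_n-6n^{-1/2}\{S_n(h_0)-\E S_n(h_0)\}\to0$ in $L^2$. In the rank case, the single index with $\nu(i)=i$ contributes only bounded terms below.

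Let $\nu'(i)$ be the second neighbour of $i$, with $\nu'(i)=i$ if there is none. Each point is the first or second neighbour of a bounded number of points \citep{stone}; for right neighbours this is obvious. By exchangeability, $\E g(X_{\nu(1)})+\E g(X_{\nu'(1)})\le c\,\E g(X_1)$ for $g\ge0$. Both neighbours converge to $X_1$ in probability. Approximation by continuous functions now gives, for every bounded measurable map $x\mapsto a_x\in L^2[0,1]$,
\begin{equation}\label{eq:stone}
 \E\|a_{X_1}-a_{X_{\nu(1)}}\|+\E\|a_{X_1}-a_{X_{\nu'(1)}}\|\to0.
\end{equation}

\emph{The conditional mean.} Write $\mathbf X=(X_1,\dots,X_n)$ and $\eta(x,x')=\langle\bar F_x,\bar F_{x'}-\bar F_x\rangle$. Then
\begin{equation}\label{eq:condmean}
 \E[S_n(h)\mid\mathbf X]=\sum_{i=1}^n\big\{\|\bar F_{X_i}\|^2+\E[h(Z_i)\mid X_i]\big\}+\Sigma_n+O(1),
\end{equation}
where $\Sigma_n=\sum_i\eta(X_i,X_{\nu(i)})$. Deleting $X_n$ changes $\Sigma_n$ by at most
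\[
 |\eta(X_n,X_{\nu(n)})|+\sum_{i:\,\nu(i)=n}\big\{|\eta(X_i,X_{\nu(i)})|+|\eta(X_i,X_{\nu'(i)})|\big\}.
\]
This quantity is bounded, and its mean tends to zero by exchangeability and \eqref{eq:stone}. The inequality of \citet{efronstein} gives $\Var(\Sigma_n)=o(n)$.

\emph{Normality.} Given $\mathbf X$, the summands of $S_n(h)$ are bounded and have a dependency graph of bounded degree. So each conditional cumulant of $S_n(h)$ is $O(n)$, uniformly in $\mathbf X$ \citep{janson}. Put $\tau_n^2=\Var(S_n(h)\mid\mathbf X)/n$. It follows that the conditional characteristic function of $n^{-1/2}\{S_n(h)-\E[S_n(h)\mid\mathbf X]\}$ is $\exp(-u^2\tau_n^2/2)+o(1)$, uniformly in $\mathbf X$. Moving one $X_i$ changes a bounded number of neighbour relations, and so changes $\tau_n^2$ by $O(1/n)$. Hence $\Var(\tau_n^2)\to0$. The classical central limit theorem applies to the first sum in \eqref{eq:condmean}. We conclude that $n^{-1/2}\{S_n(h)-\E S_n(h)\}$ has characteristic function
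\begin{equation}\label{eq:chf}
 \exp\big\{-u^2\Var(S_n(h))/(2n)\big\}+o(1).
\end{equation}

\emph{The covariance.} Let $h\in H$ be bounded, and put $a_x(v)=\Cov(\mathbf 1\{\tilde Y_1\ge v\},h(Z_1)\mid X_1=x)$. Given $\mathbf X$, the covariance of $S_n(0)$ and $\sum_ih(Z_i)$ equals
\[
 \sum_{i=1}^n\big\{\langle a_{X_i},\bar F_{X_{\nu(i)}}\rangle+\langle a_{X_{\nu(i)}},\bar F_{X_i}\rangle\big\}+O(1).
\]
By \eqref{eq:stone} and \eqref{eq:condmean},
\begin{align*}
 \frac1n\Cov\Big(S_n(0),\sum_ih(Z_i)\Big)&\to2\,\E\langle a_{X_1},\bar F_{X_1}\rangle+\E\big[h(Z_1)\|\bar F_{X_1}\|^2\big]\\
 &=\E\Big[h(Z_1)\Big\{2\int_0^{\tilde Y_1}\bar F_{X_1}(v)\,\mathrm dv-\|\bar F_{X_1}\|^2\Big\}\Big].
\end{align*}
Thus $\Cov(T_n,\G_n(h))\to\langle\varphi,h\rangle$ with $\varphi$ as in \eqref{eq:phi}. Applying \eqref{eq:chf} to $h_0+h/6$ proves \eqref{eq:JN} for bounded $h$. The general case follows by approximation in $H$. Corollary \ref{cor:normal} and Theorem \ref{thm:pivot} complete the proof. \qed

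\end{document}
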